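\documentclass[english,twoside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\uU}{{\underline U}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sA}{\mathsf A}
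\newcommand{\sB}{\mathsf B}
\newcommand{\sR}{\mathsf R}
\newcommand{\bw}{\mathbf w}
\newcommand{\bi}{\mathbf i}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tA}{\widetilde A}
\newcommand{\Lref}{\Lambda_{\rm ref}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\renewcommand{\d}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\diag}{diag}

\title{Stability and instability in systems of balance laws:\\ shocks and characteristic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider non-degenerate traveling waves of strictly hyperbolic systems of balance laws of any size, with any finite number of shocks and of characteristic points. We prove that spectral stability with a gap implies nonlinear exponential orbital stability under piecewise smooth perturbations, and that spectral instability implies nonlinear instability. The proof of stability needs no high-frequency damping estimate, but it loses derivatives. We give an explicit condition under which there is no loss, down to Lipschitz regularity. We also show that the loss cannot be removed in general, by constructing a spectrally stable wave that is unstable from $\mathcal C^k$ to $\mathcal C^k$ for every $k$.
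\end{abstract}

\tableofcontents

\section*{Introduction}

This article is about the large-time behavior of solutions to strictly hyperbolic systems of balance laws
\begin{equation}\label{eq-u}
\d_tu+\d_x\big(f(u)\big)=g(u),\qquad u:\RR_+\times\RR\to\RR^n,
\end{equation}
that start close to a traveling wave. Two kinds of points put these waves out of reach of classical stability theory: shocks, and characteristic (or sonic) points, where a characteristic speed equals the speed of the wave. They cannot be studied separately, since two consecutive Lax shocks of the same family always enclose a characteristic point.

The scalar case is well understood. Duch\^ene and Rodrigues \cite{DR1,DR2} showed that the stability of a non-degenerate wave, spectral as well as nonlinear, is decided by signs at infinity, at shocks and at characteristic points. Weighted topologies were then treated in~\cite{GR}. The proofs for discontinuous waves extend each smooth piece to the whole line and glue the resulting solutions. This works only for one equation, and \cite{DR2} leaves open the construction of a general theory for systems.

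For systems, the nonlinear results that we know of cover smooth non-characteristic profiles \cite{MZ}, hydraulic shocks of the Saint-Venant equations \cite{YZ,FRYZ}, and, in the work of Faye and Rodrigues \cite{FR}, piecewise constant shocks of general systems under $H^2$ perturbations. B\"arlin \cite{Bar} has obtained $L^\infty$ damping estimates for general non-characteristic profiles with at most one shock.\footnote{Stability theorems for non-constant profiles with a shock are announced in \cite{FRYZ} and \cite{Bar}. We have not seen them, and we claim no priority for non-characteristic profiles with a single shock.} In the presence of characteristic points, there are a spectral theory and linear damping estimates for roll waves \cite{JNRYZ,RZ}, and a nonlinear theorem for transonic flows of a barotropic gas in a finite nozzle \cite{OS}.

Here we treat arbitrary strictly hyperbolic systems and non-degenerate waves with any finite number of shocks and characteristic points. There is no assumption of small amplitude, symmetrizability or genuine nonlinearity, and perturbations need not be localized. We prove (Theorem~\ref{T.main}) that a wave is nonlinearly unstable as soon as it has
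\begin{itemize}
\item a linearly unstable endstate; or
\item a characteristic point that attracts the characteristics of its family; or
\item an eigenvalue of positive real part, with a piecewise smooth eigenfunction.
\end{itemize}
Conversely, if these three features are absent with a spectral gap, and the translation eigenvalue is simple, then small piecewise smooth perturbations that respect the shock structure converge exponentially fast to a translate of the wave. When $n=1$ the three criteria are those of~\cite{DR2}. Exponential weights are allowed, so that convective stability is included.

The stability theorem asks for more derivatives on the data than it controls on the solution. Two further results describe this loss.
\begin{itemize}
\item There is no loss in $\mathcal C^k$ when an explicit exponent $\Lambda_k$ is negative (Theorem~\ref{T.noloss}). For spectrally stable waves with at most one shock, this holds for all large $k$. The case $k=1$ is allowed, which answers the question of Lipschitz regularity raised in~\cite{FR}.
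\item The loss is unavoidable in general (Theorem~\ref{T.loss}). A $4\times4$ system has a spectrally stable wave, with two shocks and one characteristic point, that is Lyapunov unstable in $\mathcal C^k$ for every $k\geq1$.
\end{itemize}

\medskip

The usual route from spectral to nonlinear stability \cite{MZ,YZ,FR} goes through a damping estimate, which slaves high derivatives to low ones. Rodrigues and Zumbrun \cite{RZ} pointed out that spectral stability may fail to provide the energy estimates used for this purpose, and Theorem~\ref{T.loss} shows that $\mathcal C^k$ damping can indeed be false. The obstruction comes from signals that bounce between shocks. Their linear stability may rely on interferences, which an arbitrarily small motion of the shocks destroys. Coron and Nguyen \cite{CN} found this mechanism for boundary feedback problems, and our example follows their idea.

We therefore let high derivatives grow. The main point is that their growth rate is bounded \emph{independently of the number of derivatives}. Across a channel without characteristic point, space derivatives behave as time derivatives, which commute with the linearized problem. At a repulsive characteristic point, each derivative improves the rate. On the other hand, spectral stability yields a polynomial resolvent bound, hence exponential decay of a low norm. Interpolation between the two estimates closes the argument. The resolvent bound rests on a diagonalization to all orders that keeps the principal part exactly, and is therefore valid across characteristic points.

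Several tools are borrowed. The formulation of the spectral problem comes from \cite{JNRYZ,DR2}, and high-frequency diagonalizations are used in \cite{JNRYZ,FR}. The different behavior of sonic and transverse modes under differentiation is explained in~\cite{RZ}. The removal of off-diagonal terms by a lower-order corrector follows \cite{MZ,FR,Bar}, and the $\ell^\infty$ condition on reflections is that of \cite{Li,CN}. Almost periodic limits of characteristic determinants are classical \cite{NRL}, and so is trading the growth of a high norm against the decay of a low one. One of our instability proofs uses the scheme of Grenier~\cite{Gre}.

\medskip

We do not treat waves on the boundary between spectral stability and instability. This leaves out periodic waves, waves that belong to families larger than their translates, and endstates whose neutral modes cannot be removed by a weight. We also exclude perturbations that create new discontinuities. Finally, for $n\geq2$ the eigenvalue condition is global, and it has to be checked for each given wave.

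Section~\ref{S.prelim} sets up the problem, and Section~\ref{S.spectral} studies the resolvent. Section~\ref{S.instab} contains the instability results. The main theorems are stated in Section~\ref{S.class}. Their stability parts are proved in Section~\ref{S.stable}, and the example is built in Section~\ref{S.example}.

\section{Preliminaries on traveling waves}\label{S.prelim}

\subsection{Structure of profiles}

We assume that $f$ and $g$ are $\mathcal C^\infty$ near the closure of the range of the profile, and we write $[h]_d=h(d^+)-h(d^-)$.

\begin{Definition}\label{D.wave}
A \emph{traveling wave} is a weak solution $\uU(x-\sigma t)$ of~\eqref{eq-u} with the following properties. The profile $\uU$ is not constant and has limits at $\pm\infty$. It is smooth up to the boundary of each component of $\Omega=\RR\setminus D$, where $D=\{d_1<\dots<d_m\}$ is finite, possibly empty. Set $A=\dd f(\uU)-\sigma{\rm Id}$ and $G=\dd g(\uU)$. The wave is \emph{non-degenerate} if
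\begin{enumerate}
\item $A$ has $n$ distinct real eigenvalues $a_1<\dots<a_n$ on $\Omega$, at the points $d_j^\pm$ and at $\pm\infty$; we denote by $r_i$ smooth unit right eigenvectors and by $\ell_i$ the dual basis;
\item the $a_i$ do not vanish at $d_j^\pm$ or $\pm\infty$, and their zeros, called \emph{characteristic points}, are simple;
\item at each $d\in D$, a basis of $\RR^n$ is formed by $[\uU]_d$, the $r_i(d^+)$ such that $a_i(d^+)>0$, and the $r_i(d^-)$ such that $a_i(d^-)<0$.
\end{enumerate}
A zero $x_\star$ of $a_i$ is \emph{repulsive} if $a_i'(x_\star)>0$ and \emph{attractive} if $a_i'(x_\star)<0$.
\end{Definition}

The third condition says that each jump is a Lax shock satisfying Majda's condition for local well-posedness. From now on we fix a non-degenerate wave. Replacing $f$ with $f-\sigma{\rm Id}$, we assume that $\sigma=0$, so that $A\uU'=g(\uU)$ and $[f(\uU)]_d=0$.

We also fix a smooth weight $\omega\geq1$, equal to $1$ near $[d_1,d_m]$ and to $e^{\mu_\pm x}$ near $\pm\infty$, such that $\omega\uU'$ is bounded. The choice $\omega\equiv1$ is always possible. Since $\uU$ solves a regular differential equation near infinity, all derivatives of $\omega\uU'$ are bounded and all derivatives of $\uU$ tend to zero. Let $\cW^k$ be the space of functions $w$ such that $\omega w\in W^{k,\infty}(\Omega)$, with norm
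\[
\|w\|_k=\sum_{l\leq k}\|\d_x^l(\omega w)\|_{L^\infty(\Omega)}.
\]
Let $\cX^k$ be the subspace where these derivatives are uniformly continuous on each component of $\Omega$. We call $w$ \emph{smooth} if it belongs to every $\cW^k$.

In the variables $\bw=(w_i)_i$, $w_i=\omega\ell_iw$, the operator $w\mapsto\lambda w+(Aw)'-Gw$ becomes
\begin{equation}\label{eq-diag}
\sA\d_x+\lambda-\sB,\qquad \sA=\diag(a_i),\qquad
\sB_{ij}=\ell_i(G-A')r_j+a_i\Big(\ell_i'r_j+\delta_{ij}\frac{\omega'}{\omega}\Big).
\end{equation}
We set $\gamma_i=\sB_{ii}$. Since $\ell_iA'r_i=a_i'$, we have $\gamma_i=\ell_iGr_i-a_i'$ at a zero of $a_i$. With $A_\pm$, $G_\pm$ the limits of $A$, $G$, define
\begin{align*}
s_\infty&=\sup\big\{\Re\lambda\,;\ \lambda\text{ is an eigenvalue of }G_\pm-(\ii\xi-\mu_\pm)A_\pm,\ \xi\in\RR\big\},\\
s_k&=\max\big(\{s_\infty\}\cup\{\gamma_i(x_\star)-k\,a_i'(x_\star)\,;\ a_i(x_\star)=0\}\big).
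\end{align*}
As $|\xi|\to\infty$ these eigenvalues expand as $-\ii\xi a_i(\pm\infty)+\gamma_i(\pm\infty)+O(1/\xi)$. Hence $s_\infty$ is finite and $\gamma_i(\pm\infty)\leq s_\infty$.

A \emph{channel} is a pair $c=(I,i)$, where $I$ is a component of $\Omega$ and $1\leq i\leq n$. A finite end of $I$ is an \emph{entrance} of $c$ if $a_i$ points into $I$ there, and an \emph{exit} otherwise. By the third condition of Definition~\ref{D.wave}, the relations $\varsigma_j[\uU]_{d_j}=[Aw]_{d_j}$ determine the scalars $\varsigma_j$ and the values of the $w_i$ at entrances in terms of their values at exits. We write the latter relation as
\begin{equation}\label{eq-K}
\bw_{\rm in}=K\,\bw_{\rm out}.
\end{equation}
A channel is \emph{transmitting} if $I$ is bounded and $a_i$ does not vanish on it. It then has one entrance and one exit, and we set
\[
E_c(\lambda)=\exp\int_I\frac{\gamma_i-\lambda}{|a_i|}\,\dd x .
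\]
Let $K_{cc'}$ be the entry of $K$ that leads from the exit of $c'$ to the entrance of $c$. Let $\Lref$ be the infimum of those $\Lambda\in\RR$ for which the matrix $(|K_{cc'}|E_{c'}(\Lambda))$, indexed by transmitting channels, has spectral radius less than $1$. We have $\Lref<+\infty$, and $\Lref=-\infty$ if $m\leq1$. Finally we set
\begin{equation}\label{eq-Lambda}
\Lambda_k=\max(s_k,\Lref).
\end{equation}

Suppose that all characteristic points are repulsive. Then $s_k$ and $\Lambda_k$ are non-increasing in $k$, and $s_k=s_\infty$ for large $k$. Moreover $a_i$ has at most one zero on a channel, and a channel containing a zero has no entrance. In particular, a non-transmitting channel has no entrance or no exit.

\subsection{Notions of stability}

\subsubsection{Nonlinear stability}

As in \cite{JNRYZ,DR2}, we compare shapes after synchronizing the shocks. Let $M=\max(m,1)$, and let $(\chi_j)_{1\leq j\leq M}$ be a smooth partition of unity with $\chi_j=1$ near $d_j$ and $\chi_j'$ compactly supported. We look for solutions in the form
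\[
u(t,x+\Psi(t,x))=\uU(x)+v(t,x),\qquad \Psi(t,x)=\sum_j\chi_j(x)\psi_j(t).
\]
System~\eqref{eq-u} becomes
\begin{align}
&\d_tv+\tA\,(\uU'+\d_xv)=g(\uU+v),\qquad \tA=\frac{\dd f(\uU+v)-\d_t\Psi\,{\rm Id}}{1+\d_x\Psi},\label{eq-v}\\
&\psi_j'\,[\uU+v]_{d_j}=[f(\uU+v)]_{d_j},\qquad 1\leq j\leq m.\label{eq-RH}
\end{align}
For small $v$, the scalar product of~\eqref{eq-RH} with $[\uU]_{d_j}$ gives $\psi_j'=S_j(v)$, where $S_j$ is a smooth function of $v(d_j^\pm)$ vanishing at zero. The other $n-1$ equations are boundary conditions for $v$. When $m=0$ the phase is ours to choose. We then pick a point $x_0$ and a linear form $\ell_0$ such that $\ell_0\uU'(x_0)=1$, and we impose
\[
\psi_1'=S_1(v):=-\kappa\,\ell_0v(t,x_0),\qquad \kappa=1+|s_\infty|.
\]

In all cases $\d_x\Psi$ depends only on $p=(\psi_j-\psi_1)_{j\geq2}$, and we obtain an autonomous system for $z=(v,p)$. We set $|z|_k=\|v\|_k+|p|$. A datum $z_0$ with $v_0\in\cX^k$ is \emph{$k$-compatible} if the boundary conditions and their time derivatives up to order $k$, computed from the equations, hold at $t=0$. This is the case if $v_0$ vanishes near $D$.

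\begin{Definition}\label{D.nonlinear}
The wave is \emph{nonlinearly stable} if, for all $j\geq1$ and $\eps>0$, there exist $k\geq j$ and $\delta>0$ such that every $k$-compatible datum with $|z_0|_k\leq\delta$ generates a global solution with $\sup_t|z(t)|_j\leq\eps$. Otherwise it is \emph{nonlinearly unstable}.
\end{Definition}

Thus instability means that some fixed norm cannot be kept small, however smooth and small the data are.

\subsubsection{Spectral stability}

Let $Z=(w,y)=(v-\Psi\uU',\psi)$. We recover $z$ as
\[
z=\cP Z:=\Big(w+\sum_j\chi_jy_j\,\uU',\ (y_j-y_1)_{j\geq2}\Big).
\]
Set $Lw=-(Aw)'+Gw$, and introduce the pencil $\cL(\lambda)=\lambda\cJ+\cL(0)$ given by
\[
\cL(\lambda)(w,y)=\Big(\lambda w-Lw,\ \big(\lambda y_j[\uU]_{d_j}-y_j[g(\uU)]_{d_j}-[Aw]_{d_j}\big)_j\Big).
\]
When $m=0$ the second component is replaced with $(\lambda+\kappa)y_1+\kappa\ell_0w(x_0)$. This only adds the eigenvalue $-\kappa<s_\infty$ to those of $L$. The nonlinear problem is equivalent to
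\begin{equation}\label{eq-Z}
\cL(\d_t)Z=\cN(\cP Z),\qquad \cN=(N_0,(N_j)_j),
\end{equation}
where, with $\d_t\Psi$ standing for $\sum_j\chi_jS_j(v)$,
\begin{align*}
N_0&=-(\tA-A)\d_xv-\big(\tA-A-\dd^2f(\uU)v+\d_t\Psi+\d_x\Psi\,A\big)\uU'+g(\uU+v)-g(\uU)-Gv,\\
N_j&=[f(\uU+v)-f(\uU)-Av]_{d_j}-S_j(v)[v]_{d_j},
\end{align*}
and $N_1=0$ if $m=0$. The map $\cN$ is smooth, loses one derivative, and vanishes to second order at $z=0$. In terms of $v$, the interior equation reads
\begin{equation}\label{eq-vL}
\d_tv=Lv+(\d_t\Psi+\d_x\Psi\,A)\,\uU'+N_0 .
\end{equation}

We call $\lambda$ an \emph{eigenvalue} if $\cL(\lambda)Z=0$ has a nonzero smooth solution. Translation invariance gives $\cL(0)Z_0=0$ for $Z_0=(-\uU',(1,\dots,1))$, and $Z_0$ spans the kernel of $\cP$. We say that $0$ is \emph{simple} if $Z_0$ spans the smooth kernel of $\cL(0)$ and $\cL(0)Z=\cJ Z_0$ has no smooth solution.

\begin{Definition}\label{D.spectral}
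The wave is \emph{spectrally stable with gap} $\theta_0>0$ if $s_\infty\leq-\theta_0$, all characteristic points are repulsive, $0$ is simple, and there is no other eigenvalue with $\Re\lambda>-\theta_0$.

It is \emph{spectrally unstable} if $s_\infty>0$, or some characteristic point is attractive, or some eigenvalue has positive real part.
\end{Definition}

\subsection{Local theory}

The first part of the next proposition is the classical local theory of Lax shocks; see \cite{LY}, and also \cite{Maj}. By finite speed of propagation it reduces to the Cauchy problem and to the problem of a single shock, and the weight only adds bounded terms of order zero.

\begin{Proposition}\label{P.local}
There exist positive $\eps_0$, $\Lambda_*$ and $C$ with the following properties.
\begin{enumerate}
\item Let $k\geq1$. Every $k$-compatible datum with $|z_0|_1<\eps_0$ generates a unique local solution \emph{of class} $\cX^k$, meaning that $v\in\bigcap_{l\leq k}\mathcal C^l([0,T];\cX^{k-l})$. It can be continued in this class as long as $|z|_1\leq\eps_0$.
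\item Let $z$ be a solution, let $Z^a$ be of class $\cX^1$, and set $\cE=\cL(\d_t)Z^a-\cN(\cP Z^a)$. As long as $|z|_1\leq\eps_0$ and $|\cP Z^a|_1\leq\eps_0$,
\[
|z(t)-\cP Z^a(t)|_0\leq Ce^{\Lambda_*t}\Big(|z(0)-\cP Z^a(0)|_0+\sup_{s\leq t}e^{-\Lambda_*s}\|\cE(s)\|_0\Big).
\]
In particular $|z(t)|_0\leq Ce^{\Lambda_*t}|z(0)|_0$.
\end{enumerate}
\end{Proposition}

\begin{proof}[Proof of the second part]
The difference $\hat z=(\hat v,\hat p)$ satisfies $\|\d_t\hat v+\tA\d_x\hat v\|_0+|\hat p'|\leq C(|\hat z|_0+\|\cE\|_0)$. Decompose $\hat v$ along the eigenvectors of $\tA$. By~\eqref{eq-RH}, its entrance values are bounded by a multiple of its exit values plus $C\|\cE\|_0$. Let $t_0$ be smaller than the time that characteristics need to cross a component of $\Omega$. For $t\leq t_0$, backward characteristics issued from exits reach $t=0$. Integrating along characteristics, we get
\[
|\hat z(t)|_0\leq C|\hat z(0)|_0+C\int_0^t|\hat z|_0+C\sup_{[0,t]}\|\cE\|_0,\qquad t\leq t_0.
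\]
We conclude by Gr\"onwall's lemma and iteration.
\end{proof}

We shall often use the Landau--Kolmogorov inequalities
\begin{equation}\label{eq-interp}
|z|_j\leq C|z|_l^{\frac{k-j}{k-l}}\,|z|_k^{\frac{j-l}{k-l}},\qquad l\leq j\leq k,\quad l<k.
\end{equation}

\begin{Lemma}\label{L.tame}
For a solution of class $\cX^k$ with $|z|_1\leq\eps_0$,
\begin{gather*}
|\d_t^lz|_j\leq C|z|_{j+l}\quad(j+l\leq k),\qquad
\|\d_t^lN_0\|_j\leq C|z|_0|z|_{j+l+1}\quad(j+l<k),\\
|\d_t^lN_j|\leq C|z|_0|z|_l\quad(l\leq k,\ 1\leq j\leq M).
\end{gather*}
\end{Lemma}

\begin{proof}
Use the equations to eliminate time derivatives. Each quantity becomes a finite sum of products of a bounded coefficient, components of $p$, and derivatives of $v$ evaluated at $x$, $d_j^\pm$ or $x_0$. The total number of derivatives is at most the index on the right-hand side. For $N_0$ and $N_j$ there are at least two factors. Every interior term contains a derivative of $\uU$ or a factor evaluated at $x$, which carries the weight, and $\omega\geq1$. Now apply~\eqref{eq-interp} to each factor.
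\end{proof}

\begin{Remark}
When $m=0$, our choice of phase does not create artificial instabilities. Suppose that $|z(0)|_j\leq\eps$ and $\inf_\phi\|u(t,\cdot+\phi)-\uU\|_j\leq\eps$ for all $t$, with $j\geq1$ and $\eps$ small. Set $b=\ell_0v(t,x_0)$. As long as $|z|_0$ is small, we have $v=b\,\uU'+O(\eps+b^2)$ in $\cX^j$. Since $L\uU'=0$, \eqref{eq-vL} gives $b'=-\kappa b+O(\eps+b^2)$. Hence $|z(t)|_j\leq C\eps$ for all $t$.
\end{Remark}

\section{Spectral problems}\label{S.spectral}

For $k\geq1$, we regard $\cL(\lambda)$ as a bounded operator from $\cD^k=\{w\in\cW^k;\ Aw'\in\cW^k\}\times\CC^M$, with its graph norm, to $\cY^k=\cW^k\times\CC^{nm}$. When $m=0$ the target is $\cY^k=\cW^k\times\CC$.

\begin{Proposition}\label{P.resolvent}
Assume that all characteristic points are repulsive, and let $k\geq1$.
\begin{enumerate}
\item If $\Re\lambda>s_k$, then $\cL(\lambda)$ is Fredholm of index zero, and $Z\in\cD^k$ is smooth whenever $\cL(\lambda)Z$ is. Thus $\cL(\lambda)$ is invertible unless $\lambda$ is an eigenvalue.
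\item The real parts of eigenvalues are bounded from above.
\item Let $\beta>\beta_1>s_k$, and assume that the eigenvalues with $\Re\lambda>\beta_1$ form a bounded set. Then $\|\cL(\lambda)^{-1}\|_{\cY^k\to\cW^k\times\CC^M}\leq C|\lambda|^{2k}$ when $\Re\lambda\geq\beta$ and $|\lambda|$ is large.
\end{enumerate}
\end{Proposition}

\begin{proof}
We write the interior equation as $(\sA\d_x+\lambda-\sB)\bw=F$, and denote by $b$ the data of the jump conditions. When $m=0$ the last row simply determines $y_1$, since $\Re\lambda>-\kappa$.

\emph{Step 1: fixed $\lambda$.} Let $\Re\lambda>s_k$. We claim that, for some $R$,
\begin{equation}\label{eq-semi}
\|\bw\|_{W^{k,\infty}}\leq C\|F\|_{W^{k,\infty}}+C\|\bw\|_{W^{k-1,\infty}(\Omega\cap(-R,R))}.
\end{equation}
Where $a_i\neq0$, the equation expresses $\d_x^kw_i$ through $F$ and lower-order derivatives of $\bw$. At $\pm\infty$, the limiting constant-coefficient operators are invertible from $W^{1,\infty}(\RR)$ to $L^\infty(\RR)$, because $\Re\lambda>s_\infty$ excludes purely imaginary spatial eigenvalues. A cut-off and a perturbation argument then bound $\bw$, and so its derivatives, near infinity.

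It remains to bound $q=\d_x^kw_i$ near a zero $x_\star$ of $a_i$. It satisfies
\[
a_iq'+(\lambda-\gamma_i+ka_i')q=H,
\]
where $H$ involves only $F$, the other components up to order $k$, and $w_i$ up to order $k-1$. These are already controlled. On a small interval $J$ around $x_\star$ we have $a_i'>0$ and $\Re(\lambda-\gamma_i+ka_i')\geq c>0$. The flow $X(s,\cdot)$ of $-a_i$ is a contraction of $J$ for $s\geq0$. Since $q$ is bounded,
\begin{equation}\label{eq-q}
q(x)=\int_0^\infty e^{-\int_0^s(\lambda-\gamma_i+ka_i')(X(\tau,x))\dd\tau}\,H(X(s,x))\,\dd s,\qquad x\in J\setminus\{x_\star\}.
\end{equation}
This proves~\eqref{eq-semi}. The last norm in~\eqref{eq-semi} is compact with respect to the first, so $\cL(\lambda)$ has closed range and finite-dimensional kernel. Its index is therefore constant on $\{\Re\lambda>s_k\}$; see \cite[Chapter~IV, \S5]{Kato}.

If $F\in W^{k+1,\infty}$, then each $w_j$ is $W^{k+1,\infty}$ away from the zeros of $a_j$. Hence $H$ is Lipschitz on $J$, and by~\eqref{eq-q} so is $q$. Since $s_{k+1}\leq s_k$, the regularity statement follows by induction.

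\emph{Step 2: diagonalization.} Below, $O(\cdot)$ refers to $|\lambda|\to\infty$ and holds with all $x$-derivatives, and all matrices are analytic in $\lambda$. For every $N$ there are $T,S={\rm Id}+O(1/\lambda)$, a diagonal $\Gamma=\diag(\gamma_i)+O(1/\lambda)$ and an off-diagonal $\sR=O(1)$ such that $\sA T=S\sA$ and
\begin{equation}\label{eq-TS}
(\sA\d_x+\lambda-\sB)\,T=S\,(\sA\d_x+\lambda-\Gamma-\lambda^{-N}\sR).
\end{equation}
For $N=0$ take $T=S={\rm Id}$. To pass from $N$ to $N+1$, set $Q_{ij}=\sR_{ij}/(a_j-a_i)$ for $i\neq j$ and $Q_{ii}=0$, so that $Q\sA-\sA Q=\sR$. Let
\[
T_1={\rm Id}+\lambda^{-N-1}Q\sA,\qquad S_1={\rm Id}+\lambda^{-N-1}\sA Q.
\]
Then $\sA T_1=S_1\sA$ exactly, and $\lambda(T_1-S_1)=\lambda^{-N}\sR$. Hence
\[
(\sA\d_x+\lambda-\Gamma-\lambda^{-N}\sR)\,T_1=S_1\big(\sA\d_x+\lambda-\Gamma+O(\lambda^{-N-1})\big),
\]
where the remainder is a multiplication operator. We absorb its diagonal part in $\Gamma$. We have never divided by $a_i$, so this holds across characteristic points. From now on $N=2k+1$.

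\emph{Step 3: one channel.} Fix $\beta_1>s_k$, and let $\Re\lambda\geq\beta_1$ with $|\lambda|$ large. On a channel $(I,i)$, write $a=a_i$ and $\gamma=\Gamma_{ii}$, and consider
\[
a\zeta'+(\lambda-\gamma)\zeta=F,
\]
with $\zeta=h$ at the entrance if there is one. We claim that there is a unique solution in $W^{k,\infty}(I)$, and that
\begin{equation}\label{eq-scalar}
\|\zeta\|_{W^{k,\infty}}\leq C|\lambda|^k(\|F\|_{W^{k,\infty}}+|h|).
\end{equation}
Let $\mathcal G(x,y)=\exp\int_y^x(\gamma-\lambda)/a$.

Suppose first that $a$ does not vanish. Since $\gamma_i(\pm\infty)<\beta_1$, we have $|\mathcal G(x,y)|\leq Ce^{-c|x-y|}$ whenever $y$ is upstream of $x$. Integration from the upstream end, finite or not, gives existence, uniqueness and an $L^\infty$ bound. By the equation, each derivative costs a factor $|\lambda|$.

Suppose now that $a$ vanishes, say at $0$. By the first case it is enough to work near $0$. The derivatives $\zeta^{(l)}(0)$, $l<k$, are determined by a triangular system with diagonal entries $\lambda-\gamma(0)+la'(0)$ and bounded off-diagonal entries. They are therefore $O(\|F\|_{W^{k,\infty}}/|\lambda|)$. After subtracting the corresponding polynomial from $\zeta$, we may assume that $F$ and $\zeta$ vanish to order $k$ at $0$. Choose $\nu\in(0,k)$ with $\gamma_i(0)-\beta_1<\nu a'(0)$. Then $|\mathcal G(x,y)|\leq(x/y)^\nu$ for $x$ small and $y$ between $0$ and $x$. Hence the only solution that is $O(|x|^k)$ is
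\[
\zeta(x)=\int_0^x\mathcal G(x,y)\frac{F(y)}{a(y)}\,\dd y,
\]
and $|\zeta(x)|\leq C|x|^k\|F\|_{W^{k,\infty}}$. Differentiating the equation and dividing by $a$, we get inductively $|\zeta^{(l)}(x)|\leq C|\lambda|^l|x|^{k-l}\|F\|_{W^{k,\infty}}$ for $l\leq k$. This proves the claim.

\emph{Step 4: jump conditions.} Set $\zeta=T^{-1}\bw$. By~\eqref{eq-TS}, \eqref{eq-scalar} and a Neumann series, the interior problem with prescribed entrance values $\zeta_{\rm in}=h$ is uniquely solvable. The solution is analytic in $\lambda$ and satisfies~\eqref{eq-scalar}. When $F=0$, it differs from the solution of the diagonal problem by $O(|\lambda|^{2k-N}|h|)=O(|h|/|\lambda|)$. Therefore
\[
\zeta_{\rm out}=\big(E(\lambda)+O(1/\lambda)\big)h+O\big(|\lambda|^k\|F\|_{W^{k,\infty}}\big),
\]
where $E(\lambda)$ multiplies by $E_c(\lambda)$ on transmitting channels and vanishes on the others.

Use $\lambda y_j$ as unknowns in the jump conditions. For large $|\lambda|$, these conditions determine $y$ and reduce to $h=(K+O(1/\lambda))\zeta_{\rm out}+O(|b|)$. The resolvent problem is thus equivalent to a square system
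\[
\cM(\lambda)h=O\big(|\lambda|^k\|F\|_{W^{k,\infty}}+|b|\big),\qquad \cM(\lambda)={\rm Id}-KE(\lambda)+O(1/\lambda),
\]
with $\cM$ analytic and bounded. Zeros of $\Delta=\det\cM$ are eigenvalues, and $\cL(\lambda)$ is invertible where $\Delta\neq0$. Since $\Delta\to1$ uniformly as $\Re\lambda\to+\infty$, we obtain the second point. We also see that the index is zero, which completes the first point.

\emph{Step 5: lower bound on $\Delta$.} For the third point it is enough to bound $|\Delta|$ from below when $\Re\lambda\geq\beta$ and $|\lambda|$ is large. Suppose that $\Delta(\lambda_\nu)\to0$, with $\Re\lambda_\nu\geq\beta$ and $|\lambda_\nu|\to\infty$. The real parts are bounded, so we may assume that $\Re\lambda_\nu\to\beta_2\geq\beta$. Along a subsequence, $\Delta(\ii\operatorname{Im}\lambda_\nu+\cdot)$ converges locally uniformly on $\{\Re\lambda>\beta_1\}$. The limit is $\det({\rm Id}-KE^*)$, where each $E_c^*$ is $E_c$ times a constant of modulus one. It vanishes at $\beta_2$ and tends to $1$ at $+\infty$. By Hurwitz's theorem, $\Delta$ has an unbounded sequence of zeros in $\{\Re\lambda>\beta_1\}$. This contradicts the assumption.
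\end{proof}

\begin{Corollary}\label{C.R}
Let the wave be spectrally stable with gap $\theta_0$, and let $k\geq1$ be such that $s_k<0$. Then $\cR(\lambda)=\cP\cL(\lambda)^{-1}:\cY^k\to\cW^k\times\CC^{M-1}$ extends analytically to $\{\Re\lambda>\max(-\theta_0,s_k)\}$. Its norm is $O((1+|\lambda|)^{2k})$ on every closed half-plane contained in this set.
\end{Corollary}

\begin{proof}
Only $\lambda=0$ needs attention. By Proposition~\ref{P.resolvent} and simplicity, $\cL(0)$ has index zero, its kernel is $\CC Z_0$, and $\cJ Z_0$ is not in its range. By Lyapunov--Schmidt reduction, $\cL(\lambda)^{-1}$ has a simple pole at $0$ whose residue has range $\CC Z_0$. This pole disappears because $\cP Z_0=0$.
\end{proof}

\section{Instability mechanisms}\label{S.instab}

\subsection{Instabilities at characteristic points}

\begin{Proposition}\label{P.inst-char}
Assume that some characteristic point is attractive. Then there exists $j$ such that, for all $k>j$ and $\delta>0$, some smooth datum with $|z_0|_k\leq\delta$, with $p_0=0$ and $v_0$ supported near that point, generates a solution that reaches $|z|_{j+1}\geq\eps_0$.
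\end{Proposition}

\begin{proof}
Let $a_i(x_\star)=0$ and $a_i'(x_\star)<0$. In this proof all coefficients are evaluated at $x_\star$. Choose $j\geq1$ so large that $\mu=\gamma_i-ja_i'>\Lambda_*$.

We first construct row vectors $c_l$, with $c_j=\ell_i$, such that $\Phi(v)=\sum_{l\leq j}c_l\,\d_x^lv(x_\star)$ satisfies
\begin{equation}\label{eq-Phi}
|\Phi(Lv)-\mu\Phi(v)|\leq C|v(x_\star)|.
\end{equation}
In $\Phi(Lv)-\mu\Phi(v)$, the coefficient of $\d_x^{j+1}v(x_\star)$ is $-\ell_iA=0$. For $1\leq l\leq j$, the coefficient of $\d_x^lv(x_\star)$ is
\[
-c_{l-1}A+c_l\big(G-(l+1)A'-\mu\big)+(\text{terms in }c_{l+1},\dots,c_j).
\]
It can be cancelled by a choice of $c_{l-1}$ if and only if the remaining terms annihilate $r_i$, and $c_{l-1}$ is then determined up to a multiple of $\ell_i$. For $l=j$ this condition is the definition of $\mu$. For $l<j$ we meet it by adding a multiple of $\ell_i$ to $c_l$, which is possible since $\ell_i(G-(l+1)A'-\mu)r_i=(j-l)a_i'\neq0$. This gives~\eqref{eq-Phi}.

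Suppose that the conclusion fails for some $k$ and $\delta$. The solutions under consideration are then global, with $|z|_{j+1}<\eps_0$. By~\eqref{eq-vL}, \eqref{eq-Phi}, Lemma~\ref{L.tame} and Proposition~\ref{P.local},
\[
\Big|\frac{\dd}{\dd t}\Phi(v)-\mu\Phi(v)\Big|\leq C|z(t)|_0\leq Ce^{\Lambda_*t}\|v_0\|_0 .
\]
Since $\Phi(v(t))$ is bounded and $\mu>\Lambda_*$, integration from $+\infty$ gives $|\Phi(v_0)|\leq C\|v_0\|_0$. By homogeneity this holds for every smooth $v_0$ supported near $x_\star$. That is impossible, because $\Phi$ has order $j\geq1$.
\end{proof}

\subsection{Instabilities at infinity and from eigenvalues}

The two other mechanisms already act in the Lipschitz norm.

\begin{Proposition}\label{P.inst-eig}
Assume that all characteristic points are repulsive, and that $s_\infty>0$ or some eigenvalue has positive real part. Then there exists $\eps>0$ such that, for all $k\geq1$ and $\delta>0$, some smooth $k$-compatible datum with $|z_0|_k\leq\delta$ generates a solution that reaches $|z|_1\geq\eps$.
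\end{Proposition}

\begin{proof}
Let $s$ be the maximum of $s_\infty$ and of the supremum of the real parts of eigenvalues. By Proposition~\ref{P.resolvent}, $0<s<\infty$. We claim that there are $\lambda_0$ with $\alpha=\Re\lambda_0>s/2$ and smooth $Z_\nu$, bounded in every norm, such that $|\cP Z_\nu|_0=1$ and $\cL(\lambda_0)Z_\nu\to0$ in every $\cY^k$.

If some eigenvalue has real part larger than $s/2$, take the constant sequence given by its eigenfunction. This is not a multiple of $Z_0$, since $\cJ Z_0\neq0$. Otherwise $s=s_\infty$. We then take an eigenpair $(\lambda_0,r_0)$ of some $G_\pm-(\ii\xi-\mu_\pm)A_\pm$ and set
\[
Z_\nu=\big(\omega^{-1}e^{\ii\xi x}\phi(x/\nu\mp\nu)\,r_0,\ 0\big),
\]
with $\phi\in\mathcal C_c^\infty$ suitably normalized.

Fix $N\geq1$ with $(N+1)\alpha>\Lambda_*$. For $\zeta(t)=\zeta(0)e^{\lambda_0t}$, set
\[
Z^a=\Re(\zeta Z_\nu)+\sum_{2\leq a+b\leq N}\zeta^a\bar\zeta^b\,Z_{ab}.
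\]
Here $Z_{ab}$ is defined recursively by requiring that $\cL(a\lambda_0+b\bar\lambda_0)Z_{ab}$ be the coefficient of $\zeta^a\bar\zeta^b$ in the Taylor expansion of $\cN(\cP Z^a)$. This coefficient involves only terms of lower degree. Since $\Re(a\lambda_0+b\bar\lambda_0)\geq2\alpha>s$, Proposition~\ref{P.resolvent} provides smooth solutions $Z_{ab}=\overline{Z_{ba}}$, bounded in every norm uniformly in $\nu$. The residual $\cE$ of $Z^a$ and its time derivatives are thus $O(|\zeta|^{N+1})+|\zeta|\,o(1)$ in every $\cY^k$, where $o(1)$ refers to $\nu\to\infty$.

Let $\eta>0$ be small, and fix $k$. For $T$ large set $\delta_T=\eta e^{-\alpha T}$, and choose $\nu$ so that the terms $o(1)$ used below are at most $\delta_T^N$. Then choose $\zeta(T)\in\{\eta,-\ii\eta\}$ so that $|\Re(\zeta(T)\cP Z_\nu)|_0\geq\eta/2$. On $[0,T]$ we have $|\zeta|\geq|\zeta(0)|=\delta_T$, so the residual is $O(|\zeta|^{N+1})$.

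In particular $\cP Z^a(0)$ satisfies the compatibility conditions of order at most $k$ up to $O(\delta_T^{N+1})$. These conditions are smooth equations on the $k$-jets of $v_0$ at the points $d_j^\pm$. The condition of order $l$ involves derivatives of order at most $l$. By~\eqref{eq-K}, its differential at zero with respect to the entrance values of $\ell_i\d_x^lv_0$ is invertible. The conditions therefore define a submersion. Hence there is a smooth $k$-compatible $z_0$ with $|z_0-\cP Z^a(0)|_k\leq C_k\delta_T^{N+1}$, and $|z_0|_k\to0$ as $T\to\infty$.

If the corresponding solution does not reach $|z|_1=\eps_0$ before time $T$, then Proposition~\ref{P.local} gives
\[
|z(T)|_0\geq\frac\eta2-C\eta^2-C_k\,e^{\Lambda_*T}\delta_T^{N+1},
\]
with $C$ independent of $k$. The last term tends to zero as $T\to\infty$. We fix $\eta$ with $C\eta\leq1/8$ and conclude with $\eps=\min(\eps_0,\eta/4)$.
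\end{proof}

\section{Classification of traveling waves}\label{S.class}

We now state the main results. The first part of Theorem~\ref{T.main} follows from Propositions~\ref{P.inst-char} and~\ref{P.inst-eig}. Everything else is proved in the next two sections.

\begin{Theorem}\label{T.main}
Consider a non-degenerate traveling wave of~\eqref{eq-u}.
\begin{enumerate}
\item If it is spectrally unstable, then it is nonlinearly unstable.
\item If it is spectrally stable with gap $\theta_0$, then it is nonlinearly stable. More precisely, for all $\theta\in(0,\theta_0)$ and $j\geq1$ there exist $k\geq j$, $\delta>0$ and $C$ such that every $k$-compatible datum with $|z_0|_k\leq\delta$ generates a global solution. Moreover there is $\psi_\infty\in\RR$ such that, for all $t\geq0$,
\begin{equation}\label{eq-decay}
|z(t)|_j+\sum_{l=1}^M\big(|\psi_l'(t)|+|\psi_l(t)-\psi_\infty|\big)\leq Ce^{-\theta t}|z_0|_k .
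\end{equation}
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{T.noloss}
Let the wave be spectrally stable with gap $\theta_0$. Let $k\geq1$ be such that the exponent~\eqref{eq-Lambda} satisfies $\Lambda_k<0$, and let $0<\theta<\min(\theta_0,-\Lambda_k)$. Then the second conclusion of Theorem~\ref{T.main} holds with this $k$ and with $j=k$.
\end{Theorem}

If $\Lref<0$, and in particular if there is at most one shock, Theorem~\ref{T.noloss} applies for all large $k$. It applies with $k=1$ if, in addition, $\ell_iGr_i<2a_i'$ at each zero of each $a_i$. For $n=1$ both conditions are automatic, because no channel is transmitting and $G=a_1'$ at characteristic points. This agrees with the Lipschitz stability proved in~\cite{DR2}.

\begin{Theorem}\label{T.loss}
There is a strictly hyperbolic $4\times4$ system with a non-degenerate wave that has two shocks and one characteristic point, is spectrally stable for $\omega\equiv1$, and has the following property. For all $k\geq1$ and $\delta>0$, some smooth datum, compatible to all orders and with $|z_0|_k\leq\delta$, generates a global solution with $\sup_t|z(t)|_k\geq1$.
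\end{Theorem}

\section{Stable waves}\label{S.stable}

\subsection{Decay of low norms}

\begin{Proposition}\label{P.low}
Let the wave be spectrally stable with gap $\theta_0$, and let $\theta\in(0,\theta_0)$. There exist $r$, $\eps>0$ and $C$ such that every solution of class $\cX^r$ on $[0,T]$ with $\sup_{[0,T]}|z|_r\leq\eps$ satisfies
\[
|z(t)|_0\leq Ce^{-\theta t}|z(0)|_r,\qquad 0\leq t\leq T.
\]
\end{Proposition}

\begin{proof}
Fix $k$ with $s_k\leq-\theta_0$, and set $q=2k+2$ and $r=k+q+2$. For $\theta'\in(\theta,\theta_0)$, define
\[
\cK(t)=\frac1{2\ii\pi}\int_{\Re\lambda=-\theta'}e^{\lambda t}(\lambda+\theta_0)^{-q}\,\cR(\lambda)\,\dd\lambda .
\]
By Corollary~\ref{C.R} the integral converges absolutely and $\|\cK(t)\|\leq Ce^{-\theta't}$. Moving the contour to the right shows that $\cK(t)=0$ for $t<0$. If $Z$ is compactly supported in time, and $\mathcal C^{q+1}$ with values in $\cX^{k+1}\times\RR^M$, then the Laplace transform gives
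\[
\cP Z=\cK*\big((\d_t+\theta_0)^q\cL(\d_t)Z\big).
\]

By translation we may assume that $\psi_1(0)=0$. Extend the solution $Z$ of~\eqref{eq-Z} beyond $0$ and $T$ by its Taylor polynomials of degree $q+1$ in time, multiplied by cut-offs of width $1$. The extension beyond $T$ does not affect the convolution at times $t\leq T$. By Lemma~\ref{L.tame}, the $\cY^k$ norm of $(\d_t+\theta_0)^q\cL(\d_t)Z$ is at most $C|z(0)|_r$ on $[-1,0]$, and at most $C|z|_0|z|_r$ on $[0,T]$. Hence
\[
\sup_{[0,T]}e^{\theta t}|z|_0\leq C|z(0)|_r+C\eps\sup_{[0,T]}e^{\theta t}|z|_0,
\]
and we take $\eps$ small.
\end{proof}

\subsection{Growth of high norms}

The next estimate is a damping estimate when $\Lambda<0$. What matters in general is that the admissible rates do not deteriorate as $k$ increases.

\begin{Proposition}\label{P.high}
Assume that all characteristic points are repulsive. Let $k\geq1$ and $\Lambda>\Lambda_k$. There exist $\eps>0$ and $C$ such that every solution of class $\cX^k$ on $[0,T]$ with $\sup_{[0,T]}|z|_1\leq\eps$ satisfies
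\[
\sup_{[0,T]}e^{-\Lambda t}|z(t)|_k\leq C|z(0)|_k+C\sup_{[0,T]}e^{-\Lambda t}|z(t)|_0 .
\]
\end{Proposition}

\begin{proof}
Set $\fr=|z|_{k-1}+|z|_1|z|_k$. We write $O(\fr)$ for continuous functions bounded by $C\fr(t)$, where $C$ may depend on $k$.

\emph{Step 1: interior equations.} Let $V=\d_x^kv$. Differentiating~\eqref{eq-vL} $k$ times, we get
\[
\omega\big(\d_tV+\tA\,\d_xV-(G-(k+1)A')V\big)=O(\fr).
\]
Indeed, the linear terms left on the right-hand side have order at most $k-1$. The nonlinear ones have at least two factors, with at most $k$ derivatives on each and at most $k+1$ in total. They are bounded by $C|z|_1|z|_k$ thanks to~\eqref{eq-interp}.

Let $\tilde a_i$ be the eigenvalues of $\tA$, and set $D_i=\d_t+\tilde a_i\d_x$. Let $\tilde\ell_i$ be $\ell_i$ composed with the $i$th eigenprojector of $\dd f(\uU+v)$. It is a left eigenvector of $\tA$, and $D_i\tilde\ell_i=a_i\ell_i'+O(|z|_1)$. With $\beta_{ij}=\sB_{ij}-k\,\ell_iA'r_j$, we obtain
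\[
D_i(\omega\tilde\ell_iV)=\sum_j\beta_{ij}\,\omega\ell_jV+O(\fr),\qquad
D_i(\omega\ell_j\d_x^{k-1}v)=(a_i-a_j)\,\omega\ell_jV+O(\fr).
\]
Therefore
\[
V_i=\omega\tilde\ell_iV+\sum_{j\neq i}\frac{\beta_{ij}}{a_j-a_i}\,\omega\ell_j\d_x^{k-1}v=\omega\ell_iV+O(\fr)
\]
satisfies
\begin{equation}\label{eq-Vi}
D_iV_i=(\gamma_i-ka_i')V_i+O(\fr).
\end{equation}
This identity holds in the sense of distributions. Since $V_i$ and the right-hand side are continuous and $\tilde a_i$ is $\mathcal C^1$, it also holds along the characteristics of $D_i$.

\emph{Step 2: boundary conditions.} The jump conditions read $\psi_j'[\uU]_{d_j}-[Av]_{d_j}=N_j$. We differentiate them $k$ times in $t$ and use Lemma~\ref{L.tame} to get
\[
\psi_j^{(k+1)}[\uU]_{d_j}-[A\,\d_t^kv]_{d_j}=O(\fr).
\]
On the other hand, \eqref{eq-vL} and Lemma~\ref{L.tame} give $\d_t^kv=(-A)^kV+O(\fr)$ near $D$. By~\eqref{eq-K},
\begin{equation}\label{eq-bc}
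\big((-a_i)^kV_i\big)_{\rm in}=K\,\big((-a_i)^kV_i\big)_{\rm out}+O(\fr).
\end{equation}
The matrix $K$ does not depend on $k$.

\emph{Step 3: weights.} Fix $\Lambda'\in(\Lambda_k,\Lambda)$. On each channel $c=(I,i)$ we construct a positive weight $\rho_c$, bounded from above and below and with bounded derivative, such that
\begin{equation}\label{eq-rho}
\gamma_i-ka_i'+a_i\rho_c'/\rho_c\leq\Lambda'.
\end{equation}

The nonnegative matrix $P=(|K_{cc'}|E_{c'}(\Lambda'))$, indexed by transmitting channels, has spectral radius less than $1$. So the positive vector $\vartheta=\sum_{l\geq0}P^l(1,\dots,1)$ satisfies $P\vartheta\leq\varrho_0\vartheta$ for some $\varrho_0<1$. On a transmitting channel with entrance $x_c$, set
\[
\rho_c(x)=\frac{|a_i(x)|^k}{\vartheta_c}\,\exp\int_{x_c}^x\frac{\Lambda'-\gamma_i}{a_i}.
\]
Then~\eqref{eq-rho} is an equality. Moreover $\rho_c=|a_i|^k/\vartheta_c$ at the entrance, and $\rho_c=|a_i|^k/(\vartheta_cE_c(\Lambda'))$ at the exit.

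On any other channel, $\gamma_i-ka_i'<\Lambda'$ near infinity and near the zero of $a_i$, because $\Lambda'>s_k$. Thus the set where this inequality fails is compact, and $a_i$ does not vanish on it. We obtain~\eqref{eq-rho} by taking $\rho_c'/\rho_c=-\phi\,a_i$, with $\phi\geq0$ compactly supported and large on that set. This determines $\rho_c$ up to a constant factor. Recall that such a channel has no entrance or no exit. We first take the factor large on channels without entrance. We then take it small on the remaining non-transmitting channels.

Let $\fm(t)=\max_c\|\rho_cV_i(t)\|_{L^\infty(I)}$. With these choices, \eqref{eq-bc} gives some $\varrho<1$ such that
\begin{equation}\label{eq-entr}
\rho_c|V_i|\leq\varrho\,\fm(t)+C\fr(t)\qquad\text{at every entrance.}
\end{equation}
Indeed, at the entrance of a transmitting channel $c$, the exits of transmitting channels contribute at most $\vartheta_c^{-1}(P\vartheta)_c\,\fm\leq\varrho_0\fm$. All other contributions have been made as small as we wish.

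\emph{Step 4: integration.} For $\eps$ small, $\tilde a_i$ has the sign of $a_i$ at the ends of each component. A backward characteristic therefore reaches either $t=0$ or an entrance. Along it, by~\eqref{eq-Vi} and~\eqref{eq-rho}, $\rho_cV_i$ solves a scalar equation with growth rate at most $\Lambda'$ and source $O(\fr)$. Let $\fm^*$ and $\fr^*$ be the suprema over $[0,T]$ of $e^{-\Lambda t}\fm$ and $e^{-\Lambda t}\fr$. Since $\Lambda'<\Lambda$, \eqref{eq-entr} yields
\[
\fm^*\leq\max\big(\fm(0),\varrho\,\fm^*\big)+C\fr^*,
\]
so that $\fm^*\leq C|z(0)|_k+C\fr^*$. Finally $|z|_k\leq C\fm+C\fr$, and by~\eqref{eq-interp} we have $\fr\leq(\eps+\eta)|z|_k+C_\eta|z|_0$ for any $\eta>0$. We conclude by taking $\eps$ and $\eta$ small.
\end{proof}

\subsection{Nonlinear stability under smooth perturbations}

\begin{proof}[Proof of the second part of Theorem~\ref{T.main}]
Choose $\theta'\in(\theta,\theta_0)$, and let $r$ be given by Proposition~\ref{P.low} for the rate $\theta'$. Set $J=\max(j,r)$ and fix $\Lambda>\max(0,\Lambda_1)$. Then $\Lambda>\Lambda_k$ for every $k$. Now choose $k>J$ so large that
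\[
\Big(1-\frac Jk\Big)\theta'-\frac Jk\,\Lambda\geq\theta .
\]
Let $\eps<\eps_0$ be small enough for Propositions~\ref{P.low} and~\ref{P.high}. On any interval $[0,T]$ where $|z|_J\leq\eps$, they give successively
\[
|z(t)|_0\leq Ce^{-\theta't}|z_0|_k,\qquad |z(t)|_k\leq Ce^{\Lambda t}|z_0|_k .
\]
By~\eqref{eq-interp}, $|z(t)|_J\leq Ce^{-\theta t}|z_0|_k$, with $C$ independent of $T$. If $C\delta<\eps$, a continuity argument and Proposition~\ref{P.local} show that the solution is global and that this bound holds for all times. Since $|\psi_l'|=|S_l(v)|\leq C|z|_0$, each phase converges exponentially fast. The limits coincide because $p(t)\to0$.
\end{proof}

\subsection{Nonlinear stability without loss of derivatives}

Proposition~\ref{P.low} is of no use at low regularity. We replace it with a compactness argument.

\begin{proof}[Proof of Theorem~\ref{T.noloss}]
It is enough to find $\eps>0$ and $C$ such that every solution of class $\cX^k$ on $[0,T]$ with $\sup_{[0,T]}|z|_1\leq\eps$ satisfies
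\begin{equation}\label{eq-claim}
|z(t)|_0\leq Ce^{-\theta t}|z(0)|_k .
\end{equation}
Indeed, Proposition~\ref{P.high} with $\Lambda=-\theta$ then gives the same bound for $|z(t)|_k$, and we conclude as above.

Suppose that~\eqref{eq-claim} fails. Then there are solutions $z^\nu$ with $\sup_t|z^\nu|_1\to0$, and times $t_\nu$ at which $e^{\theta t}|z^\nu(t)|_0$ attains its maximum, such that this maximum exceeds $\nu|z^\nu(0)|_k$. By Proposition~\ref{P.local}, $t_\nu\to\infty$. After a spatial translation we may assume that $\psi_1^\nu(t_\nu)=0$. Set
\[
\widetilde Z^\nu(t)=(\tilde w^\nu,\tilde y^\nu)(t)=\frac{Z^\nu(t_\nu+t)}{|z^\nu(t_\nu)|_0},\qquad -t_\nu\leq t\leq0 .
\]
Proposition~\ref{P.high} gives $|\cP\widetilde Z^\nu(t)|_k\leq Ce^{-\theta t}$. Integrating the equations for the phases and using Lemma~\ref{L.tame}, we deduce that
\[
|\cP\widetilde Z^\nu(0)|_0=1,\qquad
\|\widetilde Z^\nu(t)\|_k+\|\d_t\widetilde Z^\nu(t)\|_0\leq Ce^{-\theta t},\qquad
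\|\cL(\d_t)\widetilde Z^\nu(t)\|_0\leq o(1)\,e^{-\theta t}.
\]
Along a subsequence, $\widetilde Z^\nu$ converges locally uniformly, up to the shocks, to a locally Lipschitz solution $Z$ of $\cL(\d_t)Z=0$ on $(-\infty,0]$. It satisfies $\|Z(t)\|_k\leq Ce^{-\theta t}$.

\emph{The limit satisfies $\cP Z=0$.} For $\Re\lambda<-\theta$, the transform $\widehat Z(\lambda)=\int_{-\infty}^0e^{-\lambda t}Z(t)\,\dd t$ belongs to $\cW^k\times\CC^M$ and solves $\cL(\lambda)\widehat Z=-\cJ Z(0)$. In particular it belongs to $\cD^k$. Thus $\cP\widehat Z(\lambda)=-\cR(\lambda)\cJ Z(0)$ on the nonempty strip $\max(-\theta_0,s_k)<\Re\lambda<-\theta$. By Corollary~\ref{C.R}, each point value of $\cP\widehat Z$ extends to an entire function of polynomial growth. This function tends to zero along the negative real axis, so it vanishes. Hence $\cP Z=0$.

\emph{Nothing escapes to infinity.} Since $\tilde y_1^\nu(0)=0$, it follows that $\tilde y^\nu(0)\to0$ and that $\tilde w^\nu(0)\to0$ locally uniformly, while $\|\tilde w^\nu(0)\|_0\to1$. So there are points $x_\nu$, tending to $+\infty$ or to $-\infty$, with $|\omega\tilde w^\nu|(0,x_\nu)\geq1/2$. Along a subsequence, $(\omega\tilde w^\nu)(t,x_\nu+x)$ converges locally uniformly to a solution $W$ of
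\[
\d_tW=L_\pm W,\qquad L_\pm=G_\pm-A_\pm(\d_x-\mu_\pm),
\]
such that $W(0,0)\neq0$ and $\|W(t)\|_{L^\infty}\leq Ce^{-\theta t}$ for $t\leq0$. Let $\phi$ have a smooth, compactly supported Fourier transform. Bounding the $L^1$ norm by the $H^1$ norm of the Fourier transform, we get $\|e^{tL_\pm^*}\phi\|_{L^1}\leq C(1+t)^{2n}e^{s_\infty t}$ for $t\geq0$. Therefore
\[
|\langle W(0),\phi\rangle|=|\langle W(-t),e^{tL_\pm^*}\phi\rangle|\leq C(1+t)^{2n}e^{(\theta+s_\infty)t}\xrightarrow[t\to\infty]{}0 .
\]
Such functions $\phi$ are dense in $L^1$, so $W(0)=0$. This is a contradiction.
\end{proof}

\section{A stable wave that loses derivatives}\label{S.example}

We prove Theorem~\ref{T.loss}. The idea is to let a scalar wave with two shocks, of a type found in \cite{DR2}, drive a linear system for $q\in\RR^3$.

\subsection{Detailed structure}

Let $f_0$ be a smooth even function with bounded derivative, and let $g_0$ be a smooth odd function, such that
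\begin{gather*}
f_0(u)=u^2/2\quad\text{and}\quad g_0(u)=u\qquad\text{for }|u|\leq3/2,\\
f_0>1/2\ \text{ on }(1,3),\qquad f_0(3)=1/2,\qquad f_0'(3)<0,\qquad g_0(3)=0,\qquad g_0'(3)=-1.
\end{gather*}
Choose an integer $c>\sup|f_0'|$ and set $h=1/c$. Define $\alpha_1$, $\alpha_2$ by $\alpha_1e^{-2h}=-13/20$ and $\alpha_2e^{-3h}=9/20$, and let
\[
P_-=\begin{pmatrix}1&0&\alpha_1\\0&1&\alpha_2\\0&0&1\end{pmatrix},\qquad
P_+=\begin{pmatrix}1&0&0\\0&1&0\\1&1&1\end{pmatrix}.
\]
Let $P(u)$ be a smooth path of invertible matrices, equal to ${\rm Id}$ for $|u|\leq3/2$ and to $P_\pm$ for $\pm u\geq2$. Set $B=P\diag(2c,c,-2c)P^{-1}$. The system is
\[
\d_tu+\d_x(f_0(u))=g_0(u),\qquad \d_tq+\d_x(B(u)q)=-q .
\]
Its speeds are $-2c<f_0'(u)<c<2c$, so it is strictly hyperbolic. It has the standing wave given by $q=0$ and
\[
u=-3\ \text{ for }x<-1,\qquad u=x\ \text{ for }|x|<1,\qquad u=3\ \text{ for }x>1.
\]
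The only characteristic point is $0$, and it is repulsive. At $x=-1$, the third condition of Definition~\ref{D.wave} holds because the columns of $P_-$ form a basis. At $x=1$ it holds because those of $P_+$ do. So the wave is non-degenerate.

\subsection{Spectral stability}

We have $s_\infty=-1$, and the linearized problem splits into a scalar part and a part for $q$. Let $\Re\lambda>-1/2$. For $|x|>1$, boundedness forces the components that travel towards the shocks to vanish.

In the scalar part, $w=0$ for $|x|>1$ and $\lambda w+xw'=0$ on $(-1,1)$. The jump conditions read $(2\lambda+1)y_1+w(-1)=0$ and $(2\lambda+1)y_2+w(1)=0$. A nonzero smooth solution exists only for $\lambda=0$, and then $w$ is constant. This eigenvalue is simple since $xw'=-1$ has no smooth solution.

For $q$, the flux $\varphi=Bq$ is continuous across the shocks. Its values on $[-1,1]$ therefore satisfy
\begin{equation}\label{eq-refl}
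\varphi_1=\alpha_1\varphi_3,\quad\varphi_2=\alpha_2\varphi_3\quad\text{at }x=-1,\qquad
\varphi_3=\varphi_1+\varphi_2\quad\text{at }x=1.
\end{equation}
The three components cross $(-1,1)$ in times $h$, $2h$ and $h$. So $\lambda$ is an eigenvalue if and only if $1=\alpha_1e^{-2h(\lambda+1)}+\alpha_2e^{-3h(\lambda+1)}$. Equivalently, $e^{h\lambda}$ is a root of
\[
\zeta^3+\tfrac{13}{20}\zeta-\tfrac9{20}=\big(\zeta-\tfrac12\big)\big(\zeta^2+\tfrac12\zeta+\tfrac9{10}\big).
\]
All roots have modulus at most $\sqrt{9/10}$. The wave is thus spectrally stable, with gap $\theta_0=\min\big(\tfrac12,\tfrac1{2h}\ln\tfrac{10}9\big)$.

\subsection{Loss of derivatives}

For $\eps>0$ small, we obtain an exact solution of the scalar equation by keeping $u=x$ between the shocks and placing the right shock at $1+\psi(t)$, where
\[
\psi'=-\frac{\psi(2+\psi)}{2(2-\psi)},\qquad\psi(0)=\eps .
\]
Thus $\psi(t)=\eps e^{-t/2}+O(\eps^2)$. On this background $q$ solves a linear problem, globally in time. Take $q(0,\cdot)=(0,0,q_3^0)$, with $q_3^0$ smooth and supported in $(-1/2,1/2)$. The resulting solution is piecewise smooth, so the data are compatible to all orders.

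The conditions~\eqref{eq-refl} still hold at $x=-1$. At the moving shock the condition becomes $(-2c-\psi')q_3=(2c-\psi')q_1+(c-\psi')q_2$. Following characteristics, we find that $Y(t)=\varphi_3(t,-1^+)$, extended by zero for $t<0$, solves
\[
Y(t)=Y_0(t)+b_1(t)\,Y(t-\tau_1(t))+b_2(t)\,Y(t-\tau_2(t)).
\]
Here $Y_0(t)=-2c\,e^{-t}q_3^0(-1+2ct)$ is an arbitrary smooth function supported in $(h/4,3h/4)$. The coefficients are smooth in $(t,\eps)$. With $\nu_1=2$ and $\nu_2=3$, they satisfy, on bounded time intervals,
\[
b_1=-\tfrac{13}{20}+O(\eps),\qquad b_2=\tfrac9{20}+O(\eps),\qquad
\tau_i(t)=\nu_ih\Big(1+\frac\eps2\,e^{-(t-h)/2}\Big)+O(\eps^2).
\]
The last formula holds because the reflection on the right shock occurs at a time $s=t-h+O(\eps)$, when the distance between the shocks is $2+\psi(s)$.

Fix an integer $N\geq2$ and set $T=(N+\frac12)h$. For $\eps$ small and $t$ near $T$, iteration gives
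\[
Y(t)=\sum_\bi b_\bi(t)\,Y_0(t_\bi(t)).
\]
The sum runs over the words $\bi=(i_1,\dots,i_l)$ in $\{1,2\}$ such that $\nu_{i_1}+\dots+\nu_{i_l}=N$. The function $t_\bi$ is the composition of the corresponding delays, and $b_\bi$ is the product of the corresponding coefficients. With $X=e^{h/2}$,
\[
t_\bi(T)=\frac h2-\frac{\eps h}2\,e^{-(T-h)/2}\sum_{j=1}^l\nu_{i_j}X^{\nu_{i_1}+\dots+\nu_{i_{j-1}}}+O(\eps^2).
\]
The last sum is a polynomial in $X$ with integer coefficients, and this polynomial determines the word. Since $h$ is a nonzero rational, $X$ is transcendental. Hence, for $\eps>0$ small, the times $t_\bi(T)$ are pairwise distinct.

Fix $k\geq1$. We take for $Y_0$ a sum of narrow bumps with disjoint supports, equal near $t_\bi(T)$ to $\operatorname{sign}(b_\bi(T))\,(t-t_\bi(T))^k/k!$. By scaling, its $W^{k,\infty}$ norm can be bounded independently of $N$ and $\eps$. Then
\[
Y^{(k)}(T)=\sum_\bi|b_\bi(T)|\,t_\bi'(T)^k\ \xrightarrow[\eps\to0]{}\ \Sigma_N,
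\]
where $\Sigma_N=\frac{13}{20}\Sigma_{N-2}+\frac9{20}\Sigma_{N-3}$, with $\Sigma_0=1$ and $\Sigma_{-1}=\Sigma_1=0$. Since $\Sigma_2$, $\Sigma_3$, $\Sigma_4$ are positive and $\frac{13}{20}+\frac9{20}>1$, we have $\Sigma_N\to\infty$.

Finally we multiply $q$ by a number $\eta>0$. Near the left shock, time derivatives of $q$ are constant-coefficient combinations of space derivatives. So, for $\eps$ small depending on $N$,
\[
|z_0|_k\leq C_k(\eps+\eta),\qquad |z(T)|_k\geq c_k\,\eta\,\Sigma_N,
\]
with positive constants that do not depend on $N$, $\eps$ or $\eta$. We choose $\eta$ small, then $N$ large, then $\eps$ small. This proves Theorem~\ref{T.loss}.\qed

\begin{Remark}
For large $k$, Theorem~\ref{T.main} shows that the solutions just constructed satisfy $|z(t)|_0\leq C|z_0|_k$. So for this wave no damping estimate can bound $\sup_t|z(t)|_k$ by a multiple of $|z_0|_k+\sup_t|z(t)|_0$, although the wave is exponentially stable.
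\end{Remark}

\begin{thebibliography}{JNRYZ}

\bibitem[B\"ar]{Bar} J.~B\"arlin. Nonlocalized damping estimates for hyperbolic systems of balance laws in one space dimension. arXiv:2604.27877, 2026.

\bibitem[CN]{CN} J.-M.~Coron and H.-M.~Nguyen. Dissipative boundary conditions for nonlinear 1-D hyperbolic systems: sharp conditions through an approach via time-delay systems. \emph{SIAM J. Math. Anal.} 47, 2015.

\bibitem[DR1]{DR1} V.~Duch\^ene and L.~M.~Rodrigues. Large-time asymptotic stability of Riemann shocks of scalar balance laws. \emph{SIAM J. Math. Anal.} 52, 2020.

\bibitem[DR2]{DR2} V.~Duch\^ene and L.~M.~Rodrigues. Stability and instability in scalar balance laws: fronts and periodic waves. \emph{Anal. PDE} 15, 2022. arXiv:2006.14236.

\bibitem[FR]{FR} G.~Faye and L.~M.~Rodrigues. Exponential asymptotic stability of Riemann shocks of hyperbolic systems of balance laws. arXiv:2207.12686, 2022.

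\bibitem[FRYZ]{FRYZ} G.~Faye, L.~M.~Rodrigues, Z.~Yang and K.~Zumbrun. Existence and stability of nonmonotone hydraulic shocks for the Saint Venant equations of inclined thin-film flow. arXiv:2307.10657, 2023.

\bibitem[GR]{GR} L.~Gar\'enaux and L.~M.~Rodrigues. Convective stability in scalar balance laws. \emph{Differential Integral Equations}, 2025.

\bibitem[Gre]{Gre} E.~Grenier. On the nonlinear instability of Euler and Prandtl equations. \emph{Comm. Pure Appl. Math.} 53, 2000.

\bibitem[JNRYZ]{JNRYZ} M.~A.~Johnson, P.~Noble, L.~M.~Rodrigues, Z.~Yang and K.~Zumbrun. Spectral stability of inviscid roll waves. \emph{Comm. Math. Phys.} 367, 2019.

\bibitem[Kat]{Kato} T.~Kato. \emph{Perturbation theory for linear operators}. Springer, second edition, 1976.

\bibitem[Li]{Li} T.-T.~Li. \emph{Global classical solutions for quasilinear hyperbolic systems}. Masson and Wiley, 1994.

\bibitem[LY]{LY} T.-T.~Li and W.-C.~Yu. \emph{Boundary value problems for quasilinear hyperbolic systems}. Duke University Mathematics Series V, 1985.

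\bibitem[Maj]{Maj} A.~Majda. The existence of multi-dimensional shock fronts. \emph{Mem. Amer. Math. Soc.} 43, 1983.

\bibitem[MZ]{MZ} C.~Mascia and K.~Zumbrun. Stability of large-amplitude shock profiles of general relaxation systems. \emph{SIAM J. Math. Anal.} 37, 2005.

\bibitem[NRL]{NRL} A.~F.~Neves, H.~de~S.~Ribeiro and O.~Lopes. On the spectrum of evolution operators generated by hyperbolic systems. \emph{J. Funct. Anal.} 67, 1986.

\bibitem[OS]{OS} M.~Ohnawa and M.~Suzuki. Asymptotic stability of transonic steady nozzle flows. arXiv:2610.33951, 2026.

\bibitem[RZ]{RZ} L.~M.~Rodrigues and K.~Zumbrun. Linear damping estimates for periodic roll wave solutions of the inviscid Saint-Venant equations and related systems of hyperbolic balance laws. arXiv:2504.12804, 2025.

\bibitem[YZ]{YZ} Z.~Yang and K.~Zumbrun. Stability of hydraulic shock profiles. \emph{Arch. Ration. Mech. Anal.} 235, 2020.

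\end{thebibliography}

\end{document}
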